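# Henselian valuations of fields with prosolvable absolute Galois groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper proves that a nonreal field with a prosolvable absolute Galois group is Henselian as soon as the Brauer groups of its finite extensions are nontrivial at two different primes. The problem comes from abstract local class field theory. Chipchakov [3] describes the norm groups of strictly quasilocal fields with a Henselian discrete valuation, making essential use of the prosolvability of their absolute Galois groups. Without a valuation, strictly quasilocal fields can have very large Galois and Brauer groups [5]. This led him to ask whether prosolvability alone forces such a field to resemble a local one [4, (2.5)]. We obtain the valuation for arbitrary fields, with no quasilocality or finiteness assumption. A structure theorem for all prosolvable absolute Galois groups follows.

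For a field $E$, we write $G_E$ for its absolute Galois group, ${\rm Br}(E)_\ell$ for the $\ell$-component of its Brauer group, and $N(L/E)$ for the norm group of a finite extension $L$. Valuations are Krull valuations, with value group $vE$. A profinite group *involves* a finite group $S$ if $S$ is a quotient of an open subgroup. It is *restricted* if it fails to involve some finite group; prosolvable groups are restricted. We put
$$B(E)=\{\ell \text{ prime}:\ {\rm Br}(L)_\ell\neq 0\text{ for some finite extension }L\text{ of }E(\sqrt{-1})\}.$$
A prime $\ell\ne{\rm char}(E)$ lies in $B(E)$ if and only if ${\rm cd}_\ell(G_{E(\sqrt{-1})})\ge 2$ [18, Ch. II].

A field $E$ is *quasilocal* if, for each finite extension $F$, every cyclic extension $L/F$ embeds in every central division $F$-algebra of index divisible by $[L:F]$. It is *strictly quasilocal* if, moreover, ${\rm Br}(F)_\ell\neq0$ whenever $F$ has a cyclic extension of degree $\ell$. The latter fields are exactly those whose finite extensions admit local class field theory [4, Proposition 3.6].

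For algebraic extensions of $\mathbb Q$, the prosolvable case of our first theorem goes back to Neukirch [15], who obtains the valuation from the Hasse principle. Jarden [9] and Pop [16] studied the corresponding problem for subgroups of free profinite products. The closest general result is due to Koenigsmann [12]: if $E$ is not Henselian and $G_E$ is restricted, then the decomposition groups of the nontrivial valuations of $E$ are all pro-$p$, for a single prime $p$. This leaves open the possibility that all these groups are trivial, which is the obstacle noted in [4]. The theory of rigid elements [1, 6, 11] creates valuations from Galois groups, but needs Sylow subgroups of a special form. The following results assume nothing about the structure of these subgroups.

**Theorem 1.1.** *Let $E$ be a field such that $B(E)$ contains two distinct primes. Then $E$ has a nontrivial Henselian valuation, or every finite group is a Galois group over some finite separable extension of $E$.*

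Equivalently, in the absolute Galois group of any field, a restricted closed subgroup whose fixed field satisfies this hypothesis lies in the decomposition group of a nontrivial valuation.

**Theorem 1.2.** *Let $E$ be a field with $G_E$ restricted, $v$ its canonical Henselian valuation (possibly trivial), and $k$ the residue field of $v$. Then $B(k)$ has at most one element. Let $\Sigma$ consist of $B(k)$ and, if it is positive, ${\rm char}(k)$. Then:*

(i) *For each prime $\ell\notin\Sigma$, the Sylow pro-$\ell$-subgroups of $G_{E(\sqrt{-1})}$ have the form $\mathbb Z_\ell^{\,r(\ell)}\rtimes\Phi$, where $r(\ell)=\dim_{\mathbb F_\ell}vE/\ell vE$ and $\Phi$ is a free pro-$\ell$-group, possibly trivial;*

(ii) *If $G_E$ has no nontrivial pronilpotent closed normal subgroup, then ${\rm cd}_\ell(G_{E(\sqrt{-1})})\le1$ for all primes $\ell$ with at most one exception.*

**Theorem 1.3.** *In the setting of Theorem 1.2, let $E$ be nonreal and quasilocal. Then:*

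(i) *${\rm Br}(E)_\ell$ embeds in the quasicyclic group $\mathbb Z(\ell^\infty)$, for each $\ell\notin\Sigma$;*

(ii) *If $E$ is strictly quasilocal and $\ell\notin\Sigma$ divides the order of $G_E$, then $vE\ne\ell vE$ and the Sylow pro-$\ell$-subgroups of $G_E$ have the form $\mathbb Z_\ell\rtimes\mathbb Z_\ell$;*

(iii) *If $E$ is strictly quasilocal, then $v$ is nontrivial unless $G_E$ is a pro-$\ell$-group for some $\ell$.*

Since $|\Sigma|\le2$, part (ii) answers affirmatively the question in [4, (2.5) (ii)] whether the Sylow subgroups have rank at most $2$ for all but two primes. The related questions on Brauer groups are discussed in Remark 5.1.

Section 2 collects standard facts. Section 3 constructs a valuation from a covering of the projective line by two multiplicative subgroups. Section 4 shows that a restricted Galois group gives rise to such a covering by norm groups. The three theorems are deduced in Section 5.

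## 2. Preliminaries

Let $\ell$ be a prime. We say that $E$ satisfies $(C_\ell)$ if $X^\ell-1$ and $X^4-1$ split over $E$. When $E$ contains a primitive $n$-th root of unity, $(a,c)_n$ is the class of the symbol algebra of degree $n$. Roots of unity are chosen compatibly, so that $\ell^{i-1}(a,c)_{\ell^i}=(a,c)_\ell$. We use the following facts (see [8, 18]).

(2.1) (i) A cyclic algebra $(L/E,\sigma,c)$ splits if and only if $c\in N(L/E)$. For a finite extension $F/E$, the kernel of ${\rm Br}(E)\to{\rm Br}(F)$ is killed by $[F:E]$.

(ii) If $X^\ell-1$ splits over $E$, then the $\ell$-torsion subgroup ${}_\ell{\rm Br}(E)$ is generated by cyclic algebras of degree $\ell$ (Merkurjev–Suslin; Teichmüller in characteristic $\ell$).

(iii) If ${\rm char}(E)=\ell$, then ${\rm Br}(E)$ is $\ell$-divisible, and each cyclic extension of degree $\ell$ lies in a $\mathbb Z_\ell$-extension (Witt).

(iv) If $E$ satisfies $(C_\ell)$ and has a cyclic extension of degree $\ell$, then it has a $\mathbb Z_\ell$-extension. Hence every finite extension of $E$ has cyclic extensions of all degrees $\ell^i$. Indeed, one uses (iii), the cyclotomic tower, or, when this tower is trivial, Kummer theory.

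The facts needed from valuation theory are as follows (see [7]).

(2.2) (i) The residues of an element with respect to two incomparable valuations can be prescribed independently.

(ii) On a field that is not separably closed, any two nontrivial Henselian valuations have a common nontrivial coarsening (F. K. Schmidt).

(iii) The residue field of the canonical Henselian valuation is separably closed or has no nontrivial Henselian valuation.

(iv) If $(E,v)$ is Henselian with residue field $k$, then $G_k=G_E/I$, where $I$ is the inertia group. The ramification group is normal in $G_E$, is pro-${\rm char}(k)$ (trivial if ${\rm char}(k)=0$), and the quotient of $I$ by it is abelian. For $\ell\ne{\rm char}(k)$, the Sylow pro-$\ell$-subgroups of $I$ are isomorphic to $\mathbb Z_\ell^{\,r(\ell)}$.

(v) Over a nontrivially valued Henselian field, smooth morphisms are open on rational points, and étale morphisms are local homeomorphisms.

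The first lemma is essentially due to Merkurjev [13].

**Lemma 2.1.** *Assume that $E$ satisfies $(C_\ell)$ and ${\rm Br}(E)_\ell\ne0$. Then every finite extension $F$ of $E$ has a cyclic extension $L$ of degree $\ell$ with $N(L/F)\neq F^*$.*

*Proof.* By (2.1) (i) and (ii), it suffices to show that ${\rm Br}(E)_\ell$ has unbounded exponent. In characteristic $\ell$ this follows from (2.1) (iii). Otherwise, choose $(b,c)_\ell\ne0$ and suppose that $\ell^e$ kills ${\rm Br}(E)_\ell$.

Put $E'=E(\mu_{\ell^{e+1}})$. If $E'\ne E$, then $E'$ is a layer of a $\mathbb Z_\ell$-extension, so every character $\theta$ of $G(E'/E)$ equals $\ell^e\theta'$ for a character $\theta'$ of $\ell$-power order of $G_E$. Hence $(\theta,c)=\ell^e(\theta',c)=0$. In either case, $c$ is the norm of some $c'\in E'$. The projection formula gives
$$\ell^e\,{\rm Cor}_{E'/E}(b,c')_{\ell^{e+1}}=(b,c)_\ell\ne0,$$
a contradiction. ∎

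**Lemma 2.2.** *Let $p\ne q$ be primes and $r\ge5$. There are a power $n$ of $p$ and a power $m$ of $q$, with $1<m<n$, such that every subgroup of $S_n$ containing an $n$-cycle and an $m$-cycle involves the alternating group $A_r$.*

*Proof.* Choose $m\ge r$ with $m\equiv1\pmod{p^3}$, and any power $n>m$ of $p$. Let $H$ contain an $n$-cycle and an $m$-cycle $\tau$. Let $\Delta$ be a minimal block of the transitive group $H$ containing the support of $\tau$, the whole set being allowed. Then $|\Delta|$ is a power of $p$ exceeding $m>p^3$, and the congruence gives $|\Delta|\ge m+3$.

The stabilizer of $\Delta$ acts primitively on $\Delta$. Indeed, suppose that it has a nontrivial block system. If $\tau$ moved a block, its support would be a union of blocks, and $p$ would divide $m$. So $\tau$ fixes every block, and its support lies in one of them, against the minimality of $\Delta$.

A primitive group containing a cycle with at least three fixed points contains the alternating group [10, Corollary 1.3]. The lemma follows. ∎

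## 3. Multiplicative subgroups open in a valuation topology

The result of this section takes the place of rigid elements in our argument.

**Theorem 3.1.** *Let $T$ and $T'$ be proper subgroups of $E^*$, not both of index $2$. Assume that*
$$\mathbb P^1(E)=T\cup\gamma(T')$$
*for some $\gamma\in{\rm PGL}_2(E)$. Then $T$ and $T'$ are open in the topology of some nontrivial valuation or archimedean absolute value of $E$.*

The idea is to recover the size of an element from its effect on a translation-invariant measure, as one does for locally compact fields. The measures come from the following known property of abelian groups (cf. [17]).

**Lemma 3.2.** *For each nonempty $W\subseteq E$, there is a finitely additive translation-invariant measure $\mu$, defined on all subsets of $E$ and with values in $[0,\infty]$, such that $\mu(W)=1$.*

*Proof.* Let $S\subseteq E$ be a finite set meeting $W$, let $|y|$ be the word length on the additive group $\langle S\rangle$, and let $\varepsilon>0$. Put
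$$\mu_{S,\varepsilon}(V)=\sum_{y\in V\cap\langle S\rangle}e^{-\varepsilon|y|}.$$
This is finite because $\langle S\rangle$ has polynomial growth. Translation by an element of $S$ changes it by a factor between $e^{-\varepsilon}$ and $e^{\varepsilon}$. Take an ultralimit of $\mu_{S,\varepsilon}/\mu_{S,\varepsilon}(W)$ as $S$ increases and $\varepsilon\to0$. ∎

*Proof of Theorem 3.1.* The hypothesis is symmetric, so we may assume that $|E^*:T|\ge3$. For $c,d\in E$, put
$$Y(c,d)=\{y\in E:\ (y-c)T'\ne(y-d)T'\}.$$
If $c\ne d$, this set contains $c$ and $d$. Its complement in $\mathbb P^1(E)$ is then $\rho_{c,d}^{-1}(T')$, where $\rho_{c,d}(y)=(y-c)/(y-d)$. These sets have two basic properties.

(3.1) (i) $Y(c,d)=Y(d,c)\subseteq Y(c,e)\cup Y(e,d)$, for all $c,d,e\in E$.

(ii) If $c\ne d$, $g\in{\rm PGL}_2(E)$ and $\infty\notin gY(c,d)$, then $gY(c,d)=Y(gc,gd)$.

The first is clear. For the second, $\rho_{c,d}\circ g^{-1}$ equals $\rho_{gc,gd}$ multiplied by the constant $\rho_{c,d}(g^{-1}\infty)$, which lies in $T'$.

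Since $\infty\notin T$, we have $\gamma^{-1}(\infty)\in T'$. Thus $\gamma^{-1}$ is the product of an element of $T'$ and some $\rho=\rho_{c,d}$. Fix these $c\neq d$ and put $Y=Y(c,d)$. The hypothesis now says that $Y\subseteq T$. In particular, $cd\ne0$.

*Step 1. For some $a\in E^*$, the set $Y$ contains two disjoint translates of $aY$.*

Take $g_1,g_2\in E^*\setminus T$ in different cosets of $T$. The sets $Y$, $g_1Y$ and $g_2Y$ are pairwise disjoint. Take $\kappa\in E^*\setminus T'$ and define $h\in{\rm PGL}_2(E)$ by $\rho(h(y))=\kappa\rho(y)$. Then $h$ maps the complement of $Y$ into $Y$, so $h(g_1Y)$ and $h(g_2Y)$ are disjoint subsets of $Y$.

By (3.1) (ii), these subsets equal $\phi_1Y$ and $\phi_2Y$ for affine maps $\phi_1,\phi_2$. The sets $\phi_1\phi_2Y$ and $\phi_2\phi_1Y$ are again disjoint subsets of $Y$. The maps $\phi_1\phi_2$ and $\phi_2\phi_1$ have the same linear coefficient $a$, which proves the claim.

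*Step 2. Two inequalities.*

Let $\mathcal N$ be the set of functions $\nu(x)=\mu(Y(0,x))$, where $\mu$ runs through all finitely additive translation-invariant measures on the subsets of $E$. By (3.1), each $\nu$ is even and subadditive, $\nu(0)=0$, and $\mu(Y(c',d'))=\nu(d'-c')$. If $\nu\in\mathcal N$ and $z\in E^*$, then $x\mapsto\nu(zx)$ lies in $\mathcal N$ as well.

Step 1 gives $2\nu(a(d-c))\le\nu(d-c)$. If $g\in E^*\setminus T$, then $Y$ is disjoint from $gY=Y(gc,gd)$. Hence (3.1) (i) gives $Y\subseteq Y(c,gc)\cup Y(gd,d)$, and so
$$\nu(d-c)\le\nu((g-1)c)+\nu((g-1)d).$$
Rescaling $\nu$, we obtain, for all $\nu\in\mathcal N$, $x\in E$ and $g\in E^*\setminus T$,
$$2\nu(ax)\le\nu(x),\qquad \nu\Big(\frac{d-c}{g-1}\,x\Big)\le\nu(cx)+\nu(dx).\tag{3.2}$$

*Step 3. Construction of a seminorm.*

Write $M_s(x)=\max_{i+j=s}\nu(c^id^jx)$, where $i,j\ge0$; this depends on $\nu$. For $e\in\{c,d\}$ and $f\in E$, let $\|f\|_e\in[0,\infty]$ be the infimum of those real $C>0$ for which there is an $s\ge0$ such that
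$$\nu(fe^sx)\le C\,M_s(x)\quad\text{for all }\nu\in\mathcal N,\ x\in E.\tag{3.3}$$
If (3.3) holds for $s$, it holds for $s+1$, since $M_s(ex)\le M_{s+1}(x)$. It follows that $\|\cdot\|_e$ is even and subadditive. If (3.3) holds for $(f,C,s)$ and $(f',C',s')$, then
$$\nu(ff'e^{s+s'}x)\le C\,M_s(f'e^{s'}x)\le CC'M_{s+s'}(x).$$
So the elements with $\|f\|_e<\infty$ form a ring $R_e$, on which $\|\cdot\|_e$ is submultiplicative. Taking $s=0$ or $s=1$ and using (3.2), we find
$$\|1\|_e\le1,\qquad\|a\|_e\le\tfrac12,\qquad\Big\|\frac{d-c}{e}\Big\|_e\le2,\qquad\Big\|\frac{d-c}{(g-1)e}\Big\|_e\le2\quad(g\in E^*\setminus T).\tag{3.4}$$

We claim that $\|1\|_c=1$ or $\|1\|_d=1$. Otherwise there are $s$ and $C<1$ such that $\nu(c^sx)$ and $\nu(d^sx)$ are always at most $CM_s(x)$. Each monomial of degree $2s$ in $c,d$ is divisible by $c^s$ or $d^s$, so $M_{2s}(1)\le CM_{2s}(1)$ for every $\nu$. But Lemma 3.2, applied to $\bigcup_{i+j=2s}Y(0,c^id^j)$, provides a $\nu$ with $0<M_{2s}(1)\le1$. This proves the claim. Fix $e$ with $\|1\|_e=1$.

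*Step 4. The topology.*

If $R_e$ is not a field, Chevalley's extension theorem places it in a valuation ring of $E$ different from $E$.

If $R_e$ is a field, then by (3.4) it contains $E^*\setminus T$. This set generates $E^*$, so $R_e=E$. A nonzero commutative normed ring has a multiplicative seminorm bounded by its norm (apply [2, Theorem 1.2.1] to the completion). We obtain an absolute value on $E$ bounded by $\|\cdot\|_e$. It is nontrivial, since $0<|a|\le\frac12$.

In both cases, (3.4) shows that the elements $1/(g-1)$, $g\in E^*\setminus T$, form a bounded set. Therefore $T$ contains a neighbourhood of $1$ and is open. Finally, the open set $g_1T$ is disjoint from $Y$, so $T'$ contains the nonempty open set $\rho(g_1T)$. Hence $T'$ is open. ∎

## 4. Covering the projective line by norm groups

We now produce the situation of Theorem 3.1 from the Galois group.

**Theorem 4.1.** *Assume that $G_E$ is restricted and that $p,q\in B(E)$ are distinct. Then there exist a finite extension $F$ of $E$ satisfying $(C_p)$ and $(C_q)$, cyclic extensions $L_p/F$ and $L_q/F$ of degrees $p$ and $q$ whose norm groups are proper subgroups of $F^*$, and $\gamma\in{\rm PGL}_2(F)$, such that*
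$$\mathbb P^1(F)=N(L_p/F)\cup\gamma\big(N(L_q/F)\big).\tag{4.1}$$

Fix $r\ge5$ such that $G_E$ does not involve $A_r$, and take $n,m$ from Lemma 2.2. Let $F_0$ be a finite extension of the prime field of $E$ over which $X^{4nm}-1$ splits. For $\ell\in\{p,q\}$, a field $K\supseteq F_0$ and $t\in K^*$, define a cyclic étale algebra of degree $\ell$ by
$$K\{t\}_\ell=\begin{cases}K[\theta]/(\theta^\ell-t)&\text{if }\ell\ne{\rm char}(K),\\ K[\theta]/(\theta^\ell-\theta-1/t)&\text{if }\ell={\rm char}(K).\end{cases}$$
The proof of Theorem 4.1 rests on three lemmas.

**Lemma 4.2.** *Let $K$ be a Henselian discrete valued field, and $L/K$ a cyclic extension with Galois group $\langle\sigma\rangle$. Let $X$ be a smooth projective geometrically integral curve over $K$, and $x\colon X\to\mathbb P^1$ a finite morphism with a $K$-point over $\infty$. Suppose that $x$ is étale over $b\in K$, and that $L$ embeds over $K$ in the residue field of every point over $b$. Then, for all $b'\in K$ sufficiently close to $b$, the algebra*
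$$\big(L/K,\ \sigma,\ (x-b')/(x-b)\big)$$
*splits over $K(X)$.*

*Proof.* Let $P_i$ be the points over $b$, with residue fields $K_i\supseteq L$. By (2.2) (v), for $b'$ near $b$ there are points $P_i(b')\in X(K_i)$ over $b'$, depending continuously on $b'$, with $P_i(b)=P_i$. Let $D(b')$ be the sum of their images under all $L$-embeddings of the $K_i$ into $K_{\rm sep}$. This is a divisor on $X_L$. For $b'$ near $b$, its norm to $X$ is the fibre $x^*(b')$.

Let $J$ be the Jacobian of $X$. As $X$ has a rational point, $J(L)={\rm Pic}^0(X_L)$. The class $\delta(b')$ of $D(b')-D(b)$ has norm zero and tends to $0$ as $b'\to b$.

Let $W$ be the Weil restriction of $J_L$ to $K$, and $W_0$ the kernel of the norm $W\to J$. Over $L$, the variety $W$ is a power of $J$, the norm is the sum, and $\sigma$ is the cyclic shift. So $1-\sigma\colon W\to W_0$ is surjective with kernel the diagonal $J$, and hence is smooth. By (2.2) (v), for $b'$ near $b$ we have $\delta(b')\in(1-\sigma)J(L)$. That is,
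$$D(b')-D(b)=(1-\sigma)D'+{\rm div}(h)$$
for a divisor $D'$ on $X_L$ and some $h\in L(X)^*$.

Taking norms gives $(x-b')/(x-b)=\kappa N(h)$ with $\kappa\in K^*$. The class in question therefore comes from ${\rm Br}(K)$. Evaluation at a rational point over $\infty$ shows that it is zero. ∎

**Lemma 4.3.** *After a finite extension of $F_0$, there exist, for each $\ell\in\{p,q\}$, a smooth projective geometrically integral curve $Z_\ell$ over $F_0$, a function $t_\ell$ with a simple zero at a point $o_\ell\in Z_\ell(F_0)$, and a dense open set $U_\ell\subseteq Z_\ell$ on which $t_\ell$ is invertible, with the following property.*

*Let $F\supseteq F_0$ be a field such that $G_F$ does not involve $A_r$. Let $z_\ell\in U_\ell(F)$, and suppose that both algebras $L_\ell=F\{t_\ell(z_\ell)\}_\ell$ are fields. Then (4.1) holds for some $\gamma\in{\rm PGL}_2(F)$.*

*Proof.* Let $K$ be the Henselization of $F_0(t)$ at $t=0$. By Kummer theory or (2.1) (iii), $K$ has totally ramified cyclic extensions $M_p\supseteq K\{t\}_p$ and $M_q\supseteq K\{t\}_q$ of degrees $n$ and $m$.

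Put $x_p=x$ and $x_q=1/x$. The rules $x_p\mapsto t$ and $x_q\mapsto t$ identify $K$ with the Henselizations of $F_0(x)$ at $0$ and at $\infty$. By weak approximation and Krasner's lemma, there is a monic separable polynomial $f$ of degree $n$ over $F_0(x)$ that defines $M_p$ over the first Henselization and $M_q\times K^{n-m}$ over the second.

Let $\mathcal A$ be the $S_n$-Galois algebra over $F_0(x)$ associated with $f$. For $H\le S_n$, let $X_H$ be the normalization of $\mathbb P^1$ in $\mathcal A^H$. Let $X_p$ be the disjoint union of the $X_H$ with $H$ containing no $n$-cycle. Let $X_q$ be the disjoint union of those with $H$ containing no $m$-cycle. These are smooth projective curves, since $F_0$ is perfect. Enlarging $F_0$, we arrange that their components are geometrically integral and have rational points over $0$ and $\infty$.

Consider the fibre of $X_p$ over the $K$-point $x_p=t$. For each $H$ that occurs, $G_K$ acts on $S_n/H$ through the group generated by an $n$-cycle, and has no fixed point. The residue fields of the fibre are therefore nontrivial subextensions of $M_p/K$, so they contain $K\{t\}_p$. The same reasoning applies to $X_q$ over $x_q=t$.

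By Lemma 4.2, there are $b_\ell\in K\setminus\{t\}$ such that the cyclic algebra defined by $K\{t\}_\ell$ and $(x_\ell-b_\ell)/(x_\ell-t)$ splits over $K(X)$, for every component $X$ of $X_\ell$.

The field $K$ is a union of function fields of curves having an $F_0$-point at which $t$ has a simple zero. Choose such a curve $Z_\ell$ so that $b_\ell\in F_0(Z_\ell)$ and the splittings already hold over $F_0(Z_\ell\times X)$. Write $t_\ell$ for $t$ on $Z_\ell$, and choose $U_\ell$ so that $t_\ell$ and $b_\ell-t_\ell$ are invertible on it. The cyclic algebra is Azumaya on the open subset of $U_\ell\times X_\ell$ where $x_\ell\ne t_\ell,b_\ell,\infty$. The Brauer group of a regular integral scheme injects into that of its function field [14, Ch. IV, 2.6]. Hence the algebra splits at every point of this open subset.

Now let $F$ and $z_\ell$ be as in the statement. Define $\gamma_\ell\in{\rm PGL}_2(F)$ by
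$$\gamma_\ell(x)=\frac{x_\ell-b_\ell(z_\ell)}{x_\ell-t_\ell(z_\ell)}.$$
Given $\xi_0\in\mathbb P^1(F)$, put $F'=F((\varepsilon))$ and $\xi=\xi_0+\varepsilon$, or $\xi=1/\varepsilon$ if $\xi_0=\infty$. By (2.2) (iv), $G_{F'}$ is an extension of $G_F$ by a prosolvable group, so it does not involve $A_r$.

Let $H$ be the Galois group over $F'$ of the specialization of $f$ at $x=\xi$. Then $\xi$ lifts to a point of $X_H(F')$. By Lemma 2.2, $H$ lacks an $n$-cycle or an $m$-cycle. So $\xi$ lifts to $X_\ell(F')$ for some $\ell\in\{p,q\}$. As $\xi$ is transcendental over $F$, the preceding paragraph shows that $\gamma_\ell(\xi)$ is a norm from $L_\ell((\varepsilon))$.

The value of $\gamma_\ell(\xi)$ is $0$ or $\pm1$, while norms from this unramified extension have value divisible by $\ell$. Thus $\gamma_\ell(\xi)$ is a unit, and its residue $\gamma_\ell(\xi_0)$ lies in $N(L_\ell/F)$. Since $\xi_0$ was arbitrary, (4.1) holds with $\gamma=\gamma_p\gamma_q^{-1}$. ∎

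**Lemma 4.4.** *For each $\ell\in\{p,q\}$, there is an integer $d_\ell$ with the following property. If $K\supseteq F_0$ is infinite and $L/K$ is cyclic of degree $\ell$, then there exist an extension $K'/K$, of degree at most $d_\ell$ and prime to $\ell$, and a point $z\in U_\ell(K')$ such that $K'\{t_\ell(z)\}_\ell\cong L\otimes_KK'$.*

*Proof.* Write $t=t_\ell$ and $o=o_\ell$. If $\ell\ne{\rm char}(F_0)$, choose $h\in F_0(Z_\ell)$ with a simple pole at $o$ and zeros of high order at all other zeros and poles of $t$. The polar divisor of $\varphi=th^\ell$ has the form $(\ell-1)o+\ell D$.

If $\ell={\rm char}(F_0)$, choose $h$ regular at $o$, with poles of high order at the other zeros of $t$. The polar divisor of $\varphi=1/t-h^\ell+h$ has the form $o+\ell D$. In both cases the degree $d_\ell$ of $\varphi$ is prime to $\ell$.

Let $a\in K$ be a Kummer or Artin–Schreier parameter of $L$. There are infinitely many choices, so we may assume that $\varphi^{-1}(a)$ lies in $U_\ell$ and avoids the zeros and poles of $h$. This fibre has degree $d_\ell$, so it contains a closed point $z$ of degree prime to $\ell$. Take $K'=K(z)$. ∎

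*Proof of Theorem 4.1.* By Lemma 4.3, it suffices to find a finite extension $F\supseteq F_0$ of $E$ and points $z_\ell\in U_\ell(F)$ for which both algebras $L_\ell$ have proper norm groups. The difficulty is that an extension made for one prime may split the algebras chosen for the other. We overcome it by using a symbol of large order.

Assume, as we may, that $p\ne{\rm char}(E)$. Choose $s$ with $p^s>d_q$. For $\ell\in\{p,q\}$, some finite extension of $E(\sqrt{-1})$ has nontrivial $\ell$-primary Brauer group. Adjoining the $\ell$-th roots of unity preserves this, by (2.1) (i). By Lemma 2.1, we may replace $E$ by a finite extension containing $F_0$ and $\mu_{p^s}$, all of whose finite extensions have cyclic extensions of degrees $p$ and $q$ with proper norm groups.

Choose $a,c\in E^*$ with $(a,c)_p\ne0$. Choose $a_0=a,a_1,\dots,a_s$ in an algebraic closure $\bar E$, with $a_{j+1}^p=a_j$. Let $P\subseteq\bar E$ be the fixed field of a Sylow pro-$p$-subgroup of ${\rm Aut}(\bar E/E)$. Finite extensions of $E$ in $P$ have degree prime to $p$, and finite extensions of $P$ have $p$-power degree. In particular, $(a,c)_p\neq0$ over $P$, and Kummer theory shows that each $P(a_{j+1})/P(a_j)$, $j<s$, is cyclic of degree $p$.

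Apply Lemma 4.4 to these $s$ extensions; necessarily $K'=K$ each time. Descending to a finite extension $E_1$ of $E$ in $P$, we obtain points $y_j\in U_p(E_1(a_j))$ such that
$$E_1(a_j)\{t_p(y_j)\}_p\cong E_1(a_{j+1}),\qquad 0\le j<s.$$
Over $E_1$, the class $(a,c)_{p^s}$ has order $p^s$.

Next choose a cyclic extension $L'/E_1$ of degree $q$ with proper norm group. Lemma 4.4 gives an extension $E_2/E_1$, of degree at most $d_q$ and prime to $q$, and a point $z_q\in U_q(E_2)$ with $E_2\{t_q(z_q)\}_q\cong L'\otimes_{E_1}E_2$.

Since $d_q<p^s$, the class $(a,c)_{p^s}$ is nonzero over $E_2$. By the projection formula, $c$ is not a norm from $E_2(a_s)$. Hence, for some $j<s$, the norm map from $E_2(a_{j+1})$ to $E_2(a_j)$ is not surjective.

Put $F=E_2(a_j)$ and $z_p=y_j$. Then $L_p\cong E_2(a_{j+1})$ has a proper norm group. The degree $[F:E_2]$ is a power of $p$, so $[F:E_1]$ is prime to $q$. By (2.1) (i), $L_q\cong L'\otimes_{E_1}F$ also has a proper norm group. ∎

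## 5. Proofs of Theorems 1.1, 1.2 and 1.3

*Proof of Theorem 1.1.* Assume that $G_E$ is restricted, and keep the notation of Section 4. Take $F,L_p,L_q$ from Theorem 4.1 and put $T_\ell=N(L_\ell/F)$. Each $F^*/T_\ell$ is a nontrivial group of exponent $\ell$, so one of them has order at least $3$. By Theorem 3.1, both $T_\ell$ are open for a nontrivial valuation or an archimedean absolute value of $F$.

What remains is the argument of Neukirch and Koenigsmann [15, 12], which we give in the form needed here. We first show that $F$ has a nontrivial valuation $w$ with one of the following properties.

(5.1) (a) $w$ has rank one, and the completion $F_w$ has cyclic extensions of degrees $p$ and $q$.

(b) The residue field of $w$ is infinite and has cyclic extensions of degrees $p$ and $q$.

Suppose first that the topology is defined by an absolute value. If $L_\ell$ split over the completion, then $T_\ell$ would be dense in $F^*$. This is impossible for a proper open subgroup. So the completion has cyclic extensions of degrees $p$ and $q$. It is neither $\mathbb R$ nor $\mathbb C$, and (a) holds.

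Otherwise the topology is defined by a valuation with no coarsening of rank one. The rings $O_w$ of its nontrivial proper coarsenings $w$ form a chain with union $F$. Their maximal ideals $\mathfrak m_w$ form a basis of neighbourhoods of $0$. Write $L_\ell=F[X]/(g_\ell)$ with $g_\ell$ monic, and take $e_\ell\in F^*\setminus T_\ell$. Choose $w$ so coarse that, for both $\ell$, we have $g_\ell\in O_w[X]$, the discriminant of $g_\ell$ and $e_\ell$ are units, and $1+\mathfrak m_w\subseteq T_\ell$.

The reduction of $O_w[X]/(g_\ell)$ is either split or a cyclic field extension of degree $\ell$. If it were split, the residue of $e_\ell$ would be a norm, giving $e_\ell\in T_\ell(1+\mathfrak m_w)=T_\ell$. So it is a field. The residue field of $w$ carries a nontrivial valuation and is therefore infinite. Thus (b) holds.

We claim that $w$ is Henselian. If not, it has distinct, hence incomparable, prolongations $w_1,w_2$ to some finite Galois extension $M$ of $F$. Let $M_i$ be the completion of $(M,w_i)$ in case (a), and its residue field in case (b). By (2.1) (iv), $M_1$ has a cyclic extension $M_1'$ of degree $n$, and $M_2$ has a cyclic extension $M_2'$ of degree $m$.

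There is a monic separable polynomial of degree $n$ over $M$ that defines $M_1'$ over $M_1$ and $M_2'\times M_2^{\,n-m}$ over $M_2$. In case (a) this follows from weak approximation and Krasner's lemma. In case (b) it follows by prescribing the two reductions, using (2.2) (i). The Galois group of this polynomial over $M$ contains an $n$-cycle and an $m$-cycle. By Lemma 2.2 it involves $A_r$, a contradiction.

Finally, let $F''$ be the normal closure of $F/E$. By (2.1) (iv), it is not separably closed. The prolongation of $w$ to $F''$ and its finitely many conjugates over $E$ are Henselian. By (2.2) (ii), their finest common coarsening $u$ is nontrivial. It is Henselian and invariant under ${\rm Aut}(F''/E)$, so it is the only prolongation of $u|_E$ to $F''$. Hence $u|_E$ is a nontrivial Henselian valuation of $E$. ∎

*Proof of Theorem 1.2.* If $k$ is separably closed, then $B(k)$ is empty. Otherwise, by (2.2) (iii), $k$ has no nontrivial Henselian valuation. The group $G_k$ is a quotient of $G_E$ and so is restricted. Theorem 1.1 gives $|B(k)|\le1$.

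Let $k_1\supseteq k(\sqrt{-1})$ be the residue field of $E(\sqrt{-1})$. For $\ell\notin B(k)$ we have ${\rm cd}_\ell(G_{k_1})\le1$, so the Sylow pro-$\ell$-subgroups of $G_{k_1}$ are free. By (2.2) (iv), for $\ell\notin\Sigma$ a Sylow pro-$\ell$-subgroup of $G_{E(\sqrt{-1})}$ is an extension of such a free group by $\mathbb Z_\ell^{\,r(\ell)}$. The extension splits, which proves (i).

Under the hypothesis of (ii), the ramification group is trivial. The inertia group is then abelian, and hence trivial too. So $G_{E(\sqrt{-1})}\cong G_{k_1}$, and (ii) follows. ∎

*Proof of Theorem 1.3.* As $E$ is nonreal and $v$ is Henselian, $k$ is nonreal. Thus $G_k$ is torsion-free, and Serre's theorem on the cohomological dimension of open subgroups gives ${\rm cd}_\ell(G_k)\le1$ for $\ell\notin\Sigma$.

Fix such an $\ell$. Let $K$ be the fixed field of a Sylow pro-$\ell$-subgroup of $G_E$, and $k'$ its residue field. Put $U=k'^*/k'^{*\ell}$ and $V=vK/\ell vK\cong vE/\ell vE$. Since ${\rm Br}(k')_\ell=0$, the description of the cohomology of Henselian fields [19] gives
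$$K^*/K^{*\ell}\cong U\oplus V,\qquad {}_\ell{\rm Br}(K)\cong(U\otimes V)\oplus\Lambda^2V,$$
where the mixed and exterior terms are given by symbols.

A cyclic extension of $K$ and a division $K$-algebra, both of degree $\ell$, descend to a finite extension of $E$. By quasilocality and (2.1) (ii), every cyclic extension of $K$ of degree $\ell$ therefore splits ${}_\ell{\rm Br}(K)$. In other words, ${}_\ell{\rm Br}(K)=(x,K^*)_\ell$ for every $x\in K^*\setminus K^{*\ell}$.

Suppose that ${}_\ell{\rm Br}(K)\ne0$, so that $V\ne0$. If $U\ne0$, take $x$ representing a nonzero element of $U$. Then $(U\otimes V)\oplus\Lambda^2V=x\otimes V$, whence $\dim U=\dim V=1$. If $U=0$, then $\Lambda^2V=x\wedge V$ for every nonzero $x\in V$, whence $\dim V=2$. In both cases ${}_\ell{\rm Br}(K)$ has order $\ell$, and (2.2) (iv) gives $G_K\cong\mathbb Z_\ell\rtimes\mathbb Z_\ell$. Since ${\rm Br}(E)_\ell$ embeds in ${\rm Br}(K)$, this proves (i).

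Now let $E$ be strictly quasilocal. If $\ell$ divides the order of $G_E$, then some finite extension of $E$ in $K$ has a cyclic extension of degree $\ell$. Its $\ell$-primary Brauer group is nonzero and embeds in ${\rm Br}(K)$. Thus (ii) follows from the preceding paragraph.

Since $G_E$ is torsion-free, every prime dividing its order also divides that of $G_{E(\sqrt{-1})}$. By strict quasilocality, every such prime lies in $B(E)$. If $v$ is trivial, then $B(E)=B(k)$ has at most one element. This proves (iii). ∎

**Remark 5.1.** (i) One prime does not suffice in Theorem 1.1. The fixed field $E$ of a Sylow pro-$p$-subgroup of $G_{\mathbb Q}$ has $B(E)=\{p\}$. It has no nontrivial Henselian valuation, since each rational prime splits in some cyclic extension of $\mathbb Q$ of degree $p$.

(ii) Formally real quasilocal fields, which Theorem 1.3 omits, were already understood. Their Brauer groups have order $2$, and their absolute Galois groups have an abelian subgroup of index $2$ with at most two generators [4, (2.1)].

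(iii) Brauer groups of nonreal quasilocal fields are divisible [5], so the groups in Theorem 1.3 (i) are zero or quasicyclic. Moreover, a Henselian quasilocal field whose value group is not divisible has a restricted absolute Galois group [4, (2.4)]. Thus, when ${\rm char}(k)=0$, Theorem 1.3 (i) also answers affirmatively the questions on Brauer groups in [4, (2.5) (ii) and (iii)], which allow one exceptional prime. When ${\rm char}(k)>0$, it gives at most two exceptional primes. We do not decide whether both can occur.

## References

[1] Arason, J. K., Elman, R., Jacob, B.: *Rigid elements, valuations, and realization of Witt rings.* J. Algebra **110**, 449–467 (1987).

[2] Berkovich, V. G.: *Spectral Theory and Analytic Geometry over Non-Archimedean Fields.* Amer. Math. Soc., 1990.

[3] Chipchakov, I. D.: *Class field theory for strictly quasilocal fields with Henselian discrete valuations.* Manuscripta Math. **119**, 383–394 (2006).

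[4] Chipchakov, I. D.: *Primarily quasilocal fields and 1-dimensional abstract local class field theory.* arXiv:math/0506515.

[5] Chipchakov, I. D.: *On the Brauer groups of quasilocal fields and the norm groups of their finite Galois extensions.* arXiv:0707.4245.

[6] Engler, A. J., Koenigsmann, J.: *Abelian subgroups of pro-$p$ Galois groups.* Trans. Amer. Math. Soc. **350**, 2473–2485 (1998).

[7] Engler, A. J., Prestel, A.: *Valued Fields.* Springer, 2005.

[8] Gille, P., Szamuely, T.: *Central Simple Algebras and Galois Cohomology.* Cambridge Univ. Press, 2006.

[9] Jarden, M.: *Prosolvable subgroups of free products of profinite groups.* Comm. Algebra **22**, 1467–1494 (1994).

[10] Jones, G. A.: *Primitive permutation groups containing a cycle.* Bull. Aust. Math. Soc. **89**, 159–165 (2014).

[11] Koenigsmann, J.: *Solvable absolute Galois groups are metabelian.* Invent. Math. **144**, 1–22 (2001).

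[12] Koenigsmann, J.: *Products of absolute Galois groups.* Int. Math. Res. Not. **2005**, 1465–1486.

[13] Merkurjev, A. S.: *Brauer groups of fields.* Comm. Algebra **11**, 2611–2624 (1983).

[14] Milne, J. S.: *Étale Cohomology.* Princeton Univ. Press, 1980.

[15] Neukirch, J.: *Kennzeichnung der $p$-adischen und der endlichen algebraischen Zahlkörper.* Invent. Math. **6**, 296–314 (1969).

[16] Pop, F.: *On prosolvable subgroups of profinite free products and some applications.* Manuscripta Math. **86**, 125–135 (1995).

[17] Rosenblatt, J. M.: *Invariant measures and growth conditions.* Trans. Amer. Math. Soc. **193**, 33–53 (1974).

[18] Serre, J.-P.: *Galois Cohomology.* Springer, 1997.

[19] Wadsworth, A. R.: *$p$-Henselian fields: $K$-theory, Galois cohomology, and graded Witt rings.* Pacific J. Math. **105**, 473–496 (1983).
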